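\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CHur}{\mathrm{CHur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Hurwitz spaces and moments of zeta functions}
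\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge2$ we prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for the zeta functions of the degree $d$ extensions of $\F_q(x)$ that have squarefree discriminant and split at infinity. We obtain the $k$-th moment, with shifts, all lower order terms and a power saving, whenever $q$ is prime to $d!$ and large in terms of $d$ and $k$. The main step is a vanishing theorem for the homology of Hurwitz spaces with coefficients in an irreducible representation $V_\lambda$ of the symplectic group, in a range that is linear in the number of rows of $\lambda$.
\end{abstract}
\maketitle

\section{Introduction}
Fix $d\ge2$. The Hurwitz space $\CHur_n$ parametrises connected $d$-fold covers of $\C$ with $n$ simple branch points, whose sheets are labelled over a fixed direction at infinity. It is a finite covering of the unordered configuration space $\Conf_n(\C)$. It is also a subspace of one of Bianchi's Hurwitz-Ran spaces \cite{Hur2}, in which branch points may collide, and which were introduced in order to compute stable homology and to model moduli spaces of curves \cite{Hur4}.

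Compactifying the total space of a cover gives a closed curve of some genus $g$. Hence each partition $\lambda$ with $\ell(\lambda)\le g$ rows gives a local system $V_\lambda$ on the corresponding component of $\CHur_n$, induced by the irreducible representation of $\Sp_{2g}$ with highest weight $\lambda$. Homology with constant coefficients counts function fields; homology with coefficients in $V_\lambda$ governs their zeta functions. The $k$-th moment involves partitions of size up to $kg$, so a stable range that deteriorates with $\lambda$ is not enough. For $d=2$ this difficulty was overcome in \cite{BDPW,MPPRW}. In this article we overcome it for all $d$.

\subsection{Statement of results}
Let $q$ be a prime power prime to $d!$. We denote by $\cF_g$ the set of isomorphism classes of simply branched covers $X\to\mathbb P^1$ of degree $d$ over $\F_q$, with $X$ smooth, projective and geometrically connected of genus $g$, such that the fibre over $\infty$ consists of $d$ labelled rational points. Averaging over $\cF_g$ is the same as averaging over the degree $d$ extensions $K/\F_q(x)$ that split completely at $\infty$ and have squarefree discriminant of degree $n=2g+2d-2$. We write
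\[
\zeta_K(s)/\zeta_{\F_q(x)}(s)=L_X(q^{1/2-s}),\qquad L_X(z)=\det(1-z\Theta_X),\qquad \Theta_X\in\mathrm{USp}_{2g},
\]
so that $L_X(1)$ is the central value.

Fix $k\ge1$. For a monic irreducible polynomial $P\in\F_q[x]$ we put $|P|=q^{\deg P}$, $y_j=(q^{-1/2}z_j)^{\deg P}$ for $1\le j\le k$, and
\begin{align*}
E_P={}&\frac{|P|}{|P|+1}\cdot\frac1{d!}\sum_{\sigma\in\fS_d}\prod_j\det(1-y_j\sigma\,|\,\C^d/\C)^{-1}\\
&+\frac{1}{|P|+1}\cdot\frac1{(d-2)!}\sum_{\sigma\in\fS_{d-2}}\prod_j\det(1-y_j\sigma\,|\,\C^{d-2})^{-1}.
\end{align*}
The following Euler product converges for $|z_j|<q^{1/6}$:
\[
A(z_1,\dots,z_k)=\prod_j(1-q^{-1/2}z_j)^{1-d}\ \prod_P\Big(E_P\prod_{i\le j}(1-y_iy_j)\Big).
\]
For $\epsilon\in\{\pm1\}^k$ we write $z^\epsilon=(z_1^{\epsilon_1},\dots,z_k^{\epsilon_k})$. The first main result is the formula predicted for this family by the recipe of \cite{CFKRS}.

\begin{athm}\label{thm:A}
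There are $q_0,g_0,\delta>0$, depending only on $d$ and $k$, such that for all $q>q_0$ prime to $d!$, all $g>g_0$ and $|z_1|=\dots=|z_k|=1$ we have
\[
\Bigg|\frac1{|\cF_g|}\sum_{X\in\cF_g}\prod_{j=1}^kz_j^{-g}L_X(z_j)-\sum_{\epsilon\in\{\pm1\}^k}\frac{A(z^\epsilon)\prod_jz_j^{-g\epsilon_j}}{\prod_{i\le j}(1-z_i^{\epsilon_i}z_j^{\epsilon_j})}\Bigg|\le q^{-\delta g};
\]
the singularities of the second sum are removable. In particular the average of $L_X(1)^k$ over $\cF_g$ differs by at most $q^{-\delta g}$ from a polynomial in $g$ with leading term
\[
A(1,\dots,1)\,\prod_{j=1}^k\frac{j!}{(2j)!}\ (2g)^{k(k+1)/2}.
\]
\end{athm}

The bound $q_0$ grows with $k$, as it does in the known case $d=2$; we do not obtain all moments for a single $q$. The second main result is the topological reason behind Theorem \ref{thm:A}. Throughout the article we put
\[
N=d(d-1)+1,\qquad L=2N+4,\qquad \kappa=\max(C_0,L),
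\]
where $C_0$ is the absolute constant of Theorem \ref{thm:hyp}.

\begin{athm}\label{thm:B}
Let $Y$ be a component of $\CHur_n$ parametrising curves of genus $g$, and let $\lambda$ be a partition with $\ell(\lambda)\le g$. Then
\[
H_i(Y;V_\lambda)=0\qquad\text{for all }\ i<\ell(\lambda)/\kappa-\kappa-2.
\]
\end{athm}

The Euler product in Theorem \ref{thm:A} comes from Hurwitz spaces with marked fibres. Let $S=S_u\sqcup S_r\subset\C$ be finite and let $n\equiv|S_r|$ modulo $2$. We denote by $M_n(S)$ the space of connected, simply branched $d$-fold covers of $\mathbb P^1$ whose branch locus is the union of $S_r$ and of $n$ points of $\C\setminus S$, equipped with an ordering of the unramified points in the fibre over each point of $S\cup\{\infty\}$.

\begin{athm}\label{thm:C}
The map $M_n(S)\to\Conf_n(\C\setminus S)$ induces an isomorphism on $H_i(-;\Q)$ whenever $n\ge L(i+2)$, independently of $S$.
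\end{athm}

\subsection{Outline of the article}
In Section \ref{sec:arcs} we study \emph{twins}, that is, pairs of branch points that can collide to a point with trivial monodromy. An arc can be pushed across a twin without changing its monodromy. From this we deduce that the poset of \emph{monochromatic} discs, over which the cover is hyperelliptic, is highly acyclic.

In Section \ref{sec:symplectic} we use this poset to reduce Theorem \ref{thm:B} to the case $d=2$.

In Section \ref{sec:marked} we prove Theorem \ref{thm:C}.

In Section \ref{sec:counting} we pass to finite fields, and in Section \ref{sec:moments} we prove Theorem \ref{thm:A}.

Appendix \ref{sec:deferred} contains the proofs of three technical lemmas.

\subsection{Motivation}
Theorem \ref{thm:A} joins two lines of work.
\begin{itemize}
\item Ellenberg, Venkatesh and Westerland \cite{EVW} showed how homological stability for Hurwitz spaces yields arithmetic statistics. Landesman and Levy \cite{LL1} proved stability with constant coefficients in general and computed the stable homology; we use their computation. For recent progress on ranges and on stable cohomology see \cite{Ma,Bi26}. For fixed $S$, results like Theorem \ref{thm:C} are due to Landesman and Levy \cite{LL2}; we give a proof because we need to know how the range depends on $S$.
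\item For $d=2$ the moment conjecture over $\F_q(x)$ was formulated in \cite{AK}. It was proved for large $q$ by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Their result is an input here, and the use of symplectic Howe duality in Section \ref{sec:moments} follows \cite{BDPW}. For $d\ge3$ the monodromy is non-abelian. The first moment for cubic number fields is studied in \cite{SST}, but we know of no earlier result covering all $k$ for some $d\ge3$.
\end{itemize}
Several techniques are borrowed. The surgery on arcs goes back to \cite{HW}, and we use it in the form of \cite{BFMWZ,SW}. Tethers come from \cite{HV}, the retraction in Proposition \ref{prop:N} is an idea of Putman \cite{Pu}, and Lemma \ref{lem:rack} is essentially due to Etingof and Gra\~na \cite{EG}.

\tableofcontents

\section{Complexes of arcs from branched covers}\label{sec:arcs}
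In this section we attach three complexes to a connected cover of a disc, and we bound the acyclicity of each in terms of the previous one.

\subsection{Heights and arcs}
\begin{nota}
For a simplicial complex $K$, or the nerve of a poset, we denote by $\Ch(K)$ the augmented rational chain complex, graded so that a simplex with $j\ge0$ vertices has degree $j$. The \emph{height} of a chain complex is the least degree in which its homology is non-zero, or $\infty$ if there is none. We put $\hgt(K)=\hgt(\Ch(K))$.
\end{nota}
Heights add under tensor products, and a complex with a finite filtration has height at least the minimum of the heights of the quotients.

All arcs are embedded and taken up to isotopy. Arcs are called disjoint if they meet at most in base points on the boundary. We use the standard consequences of the existence of geodesic representatives: a system of disjoint arcs is determined by the isotopy classes of its members; finitely many classes can be represented so that any two admitting disjoint representatives are disjoint; and links are computed in the cut surface.

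\begin{lem}\label{lem:flow}
Let $\Sigma$ be a disc with finitely many punctures, and let $\Delta\subset\partial\Sigma$ be a finite, non-empty set of base points.
\begin{enumerate}
\item[(a)] Fix $r\ge1$ and $s$ interior points, called \emph{sites}. An \emph{$r$-arc} is an arc that starts in $\Delta$, passes through exactly $r$ sites and ends at the last of them. The complex of systems of disjoint $r$-arcs has height at least $\fl{s/2r}$.
\item[(b)] Fix $s$ disjoint arcs in the interior, again called \emph{sites}, a connected covering $\hat\Sigma\to\Sigma$, and a lift of each site and of each base point. A \emph{tether} is an arc from $\Delta$ to an endpoint of a site, otherwise missing all sites, which lifts to an arc between the chosen lifts. The complex of systems of disjoint tethers to distinct sites has height at least $\fl{s/2}$.
\end{enumerate}
\end{lem}
The proof of Lemma \ref{lem:flow} is in Subsection \ref{subsec:flow}.

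\subsection{Twins}
\begin{defn}
A \emph{covered disc} $\D$ consists of a closed disc $D$ with a base point $*\in\partial D$, two disjoint finite sets of interior points, called \emph{active} and \emph{passive}, and a surjective homomorphism $\phi$ from the fundamental group of their complement to $\fS_d$. We require that $\phi$ sends a small loop around any active point to a transposition.
\end{defn}
Arcs in $\D$ always avoid the passive points. For the rest of the section $\D$ is a covered disc with $n$ active points.

\begin{defn}
A \emph{twin} is an arc in the interior of $D$ that joins two active points, contains no other one, and around which the monodromy is trivial. A system of disjoint twins is \emph{admissible} if $\phi$ is still surjective on its complement. Admissible systems form a simplicial complex $\cN(\D)$.
\end{defn}
The cover over the complement of a twin extends uniquely to an unbranched cover across it. We call this operation \emph{deleting} the twin.

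\begin{prop}\label{prop:N}
We have $\hgt(\cN(\D))\ge\fl{n/2N}$.
\end{prop}
\begin{proof}
Let $\mathcal U$ be the complex whose simplices are disjoint systems of twins and of $N$-arcs from $*$ through active points, such that the twins form an admissible system. Filter $\Ch(\mathcal U)$ by the number of twins. The summand of the graded complex belonging to a system $\sigma$ of twins is the chain complex of the $N$-arcs missing $\sigma$, shifted by $|\sigma|$. By Lemma \ref{lem:flow}(a) it has height at least $|\sigma|+\fl{(n-2|\sigma|)/2N}\ge\fl{n/2N}$. It now suffices to show that $\cN(\D)$ is a retract of $\mathcal U$.

Let $b$ be an $N$-arc, and let $U_b$ be a thin disc around the part of $b$ between its first and last active points. There are $(N-1)/2$ transpositions in $\fS_d$, so the monodromy tuple of $U_b$ contains some transposition $s$ three times. Hurwitz moves bring it to the form $(s,s,s,\dots)$. The first two points are then joined by a twin $r(b)\subset U_b$, whose removal does not change the monodromy group of $U_b$.

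For a simplex of $\mathcal U$, the discs $U_b$ can be taken disjoint from each other and from the twins of the simplex. Replacing each $b$ by $r(b)$ therefore gives an admissible system. This is the required retraction.
\end{proof}

\subsection{Tethered twins}
We fix a transposition $t\in\fS_d$.
\begin{defn}
A \emph{tethered twin} is a $2$-arc from $*$ such that the segment between its two active points is a twin, and such that the monodromy around the first point, approached along the initial segment, is $t$. The initial segment is its \emph{tether}. We denote by $\cT(\D)$ the complex of systems of disjoint tethered twins whose twins form an admissible system.
\end{defn}

\begin{prop}\label{prop:T}
We have $\hgt(\cT(\D))\ge\fl{n/L}$.
\end{prop}
\begin{proof}
Consider triples $(\tau,\sigma',\sigma'')$, where $\tau$ is a simplex of $\cT(\D)$ and $\sigma',\sigma''$ are systems of twins. Each of the three may be empty. We require that they are mutually disjoint and that all twins involved form an admissible system.

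Let $K$ be the vector space spanned by such triples, oriented by an ordering of $\tau\sqcup\sigma''$ and graded by $|\tau|+|\sigma''|$. Its differential is the alternating sum, over the elements of $\tau\sqcup\sigma''$, of the following operations:
\begin{itemize}
\item for an element of $\tau$, forget its tether and put its twin into $\sigma'$;
\item for an element of $\sigma''$, take the triple obtained by moving it into $\sigma'$, minus the triple obtained by omitting it.
\end{itemize}
Operations on different elements commute, so $K$ is a chain complex.

There is a chain map $K\to\Ch(\cT(\D))$ sending $(\tau,\sigma',\emptyset)$ to $\tau$ and all other triples to $0$. Filter both sides by $|\tau|$. For fixed $\tau$, the pairs $(\sigma',\sigma'')$ index the cells of the union of the cubes $[0,1]^\sigma$, where $\sigma$ runs over the empty set and the simplices of $\cN(\D\setminus\tau)$. This union is star-shaped, so the map is a quasi-isomorphism.

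Now filter $K$ by $p=|\tau|+|\sigma'|$, which the differential does not decrease. The graded complex is a direct sum of double complexes $K_\sigma$, one for each admissible system $\sigma$ of $p$ twins, where $\sigma$ is the union of $\sigma'$ and the twins of $\tau$. One differential forgets tethers, and the other omits elements of $\sigma''$. We bound the height of $K_\sigma$ in two ways.

First fix $\tau$. Then $\sigma''$ runs over the complex $\cN$ of the covered disc obtained by cutting along $\tau$ and collapsing the twins of $\sigma'$ to passive points. Hence $\hgt(K_\sigma)\ge\fl{(n-2p)/2N}$ by Proposition \ref{prop:N}.

Next fix $\sigma''$. Delete the twins of $\sigma$, and let $\Sigma$ be the complement in $D$ of $\sigma''$ and of all marked points not lying on $\sigma$. Let $\hat\Sigma\to\Sigma$ be the covering associated with the conjugation action of $\fS_d$ on transpositions. It is connected, by admissibility. The transposition $t$ gives a lift of $*$. Each twin of $\sigma$ has a preferred lift, namely the transposition of nearby sheets that was the monodromy at its endpoints. With these choices $\tau$ runs exactly over the complex of Lemma \ref{lem:flow}(b), with the twins of $\sigma$ as sites. Hence $\hgt(K_\sigma)\ge\fl{p/2}$.

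Put $h=\fl{n/L}$. If $p\ge2h$ the second bound is at least $h$. Otherwise $n-2p>n-4h\ge2Nh$, and the first bound is at least $h$.
\end{proof}

\subsection{Monochromatic discs}
In this subsection $\D$ has no passive points. We fix a small interval $I\subset\partial D$ around $*$.
\begin{defn}
Let $E\subset D$ be the disc between $I$ and an arc that joins the endpoints of $I$ and avoids the active points. We write $|E|$ for the number of active points in $E$. We call $E$ \emph{monochromatic} if its monodromy group is $\langle t\rangle$ and the monodromy group of $D\setminus E$ is $\fS_d$. Isotopy classes of monochromatic discs, ordered by inclusion, form a poset $\cP(\D)$.
\end{defn}
The closure of $D\setminus E$ is again a covered disc, with the cutting arc in the role of $I$ and with sheets labelled by transport through $E$. This identifies $\cP(\D)_{>E}$ with $\cP(\D\setminus E)$.

\begin{prop}\label{prop:P}
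We have $\hgt(\cP(\D))\ge\fl{n/L}$.
\end{prop}
\begin{proof}
We use induction on $n$. Sending $\tau$ to a regular neighbourhood of $I\cup\tau$ gives a map $f$ from the poset of simplices of $\cT(\D)$ to $\cP(\D)$. Every $2$-arc in a monochromatic disc $E$ is a tethered twin, and every system of them is admissible. Thus $f^{-1}(\le E)$ is the poset of simplices of the complex of $2$-arcs in $E$, which has height at least $\fl{|E|/4}$.

The mapping cylinder of $f$ is a poset equivalent to $\cP(\D)$. Divide its chain complex by that of the source of $f$, and filter the quotient by the size of the smallest element $E\in\cP(\D)$ in a chain. The graded pieces are the complexes $\Ch(f^{-1}(\le E))\otimes\Ch(\cP(\D)_{>E})$, shifted by $1$. By induction they have height at least
\[
1+\fl{|E|/4}+\fl{(n-|E|)/L}\ge\fl{n/L}.
\]
We conclude by Proposition \ref{prop:T}.
\end{proof}

\section{Homology with symplectic coefficients}\label{sec:symplectic}
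In this section we prove Theorem \ref{thm:B}. We denote by $B_e$ the braid group on $e$ strands.

\subsection{The hyperelliptic case}
The group $B_{2h+1}$ acts on the first homology of the double cover of a disc branched at $2h+1$ points, and hence on the irreducible representations $V_\mu$ of $\Sp_{2h}$. By \cite{MPPRW}, the groups $H_i(B_{2h+1};V_\mu)$ are stable in a range that is linear in $h$ and independent of $\mu$. By \cite{BDPW}, the stable groups vanish for $i<|\mu|/4$. Together these results give the following.

\begin{thm}[\cite{BDPW,MPPRW}]\label{thm:hyp}
There is an absolute constant $C_0$ such that, for all $h$ and all $\mu$ with $\ell(\mu)\le h$, we have $H_i(B_{2h+1};V_\mu)=0$ for $i<\min(h,|\mu|)/C_0-C_0$.
\end{thm}
Since $\ell(\mu)\le\min(h,|\mu|)$, the vanishing holds in particular for $i<\ell(\mu)/\kappa-\kappa$.

\subsection{Braid groups of subdiscs}
Let $Y$, $g$ and $\lambda$ be as in Theorem \ref{thm:B}. A point of $Y$ gives a covered disc $\D$ with $n$ active points and no passive ones, and a closed curve $X$ of genus $g$. The space $Y$ is aspherical, and its fundamental group $\Gamma\subset B_n$ is the stabiliser of $\phi$. The Riemann--Hurwitz formula gives $2g\le n-1$.

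\begin{lem}\label{lem:subdisc}
Let $E\subset D$ be a disc containing $e$ active points, whose monodromy group has order at most $2$. Then its braid group $B_e$ lies in $\Gamma$, and
\[
H_i(B_e;V_\lambda)=0\qquad\text{for }\ i<b(e):=\frac{\ell(\lambda)-n+e}{\kappa}-\kappa-1.
\]
\end{lem}
\begin{proof}
All points of $E$ have the same monodromy, so $B_e\subset\Gamma$.

Suppose first that $e=2h+1$. The preimage of $E$ consists of $d-2$ discs and a hyperelliptic surface of genus $h$ with one boundary curve. So $B_e$ acts on $H_1(X)$ through a standard subgroup $\Sp_{2h}\subset\Sp_{2g}$. By the symplectic branching rule, if $V_\mu$ occurs in the restriction of $V_\lambda$ from $\Sp_{2g}$ to $\Sp_{2g-2}$, then $\mu_j\ge\lambda_{j+2}$ for all $j$. Hence every $V_\mu$ occurring in the restriction to $\Sp_{2h}$ satisfies
\[
\ell(\mu)\ge\ell(\lambda)-2(g-h)\ge\ell(\lambda)-n+e.
\]
By Theorem \ref{thm:hyp} the homology vanishes even for $i<b(e)+1$.

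For even $e$ we use induction; note that $b(0)<0$. Consider the complex of $1$-arcs in $E$. The vertices of a simplex are ordered at the base point. The group $B_e$ acts transitively on simplices with $p$ vertices, and a stabiliser is the braid group $B_{e-p}$ of a smaller disc. By Lemma \ref{lem:flow}(a) there is a spectral sequence
\[
E^1_{p,j}=H_j(B_{e-p};V_\lambda),\qquad p\ge0,
\]
converging to zero in total degrees less than $\fl{e/2}$.

Let $i<b(e)$. Then $i<\fl{e/2}$, so $E^1_{0,i}$ must be killed by differentials from the groups $E^1_{p,i-p+1}$ with $p\ge1$. For $p=1$ this group vanishes by the odd case, as $b(e)\le b(e-1)+1$. For $p\ge2$ it vanishes by induction, as $b(e)-p+1\le b(e-p)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Adjoin to $\cP(\D)$ a least element $\emptyset$, with $|\emptyset|=0$. The resulting poset is contractible, so its $\Gamma$-equivariant homology with coefficients in $V_\lambda$ is $H_*(Y;V_\lambda)$. Filter its unaugmented chain complex by the size of the smallest element of a chain. The graded complex is $\bigoplus_E\Ch(\cP(\D)_{>E})$. By Shapiro's lemma it suffices to bound below the degrees of the hyperhomology groups
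\[
H_*\big(\Gamma_E;\,V_\lambda\otimes\Ch(\cP(\D)_{>E})\big),
\]
where $\Gamma_E$ is the stabiliser of $E$.

Put $e=|E|$. The subgroup $B_e$ is normal in $\Gamma_E$ and acts trivially on $\cP(\D)_{>E}$. By the Hochschild--Serre spectral sequence, Lemma \ref{lem:subdisc} and Proposition \ref{prop:P}, the hyperhomology vanishes in degrees less than
\[
b(e)+\fl{(n-e)/L}\ \ge\ \ell(\lambda)/\kappa-\kappa-2,
\]
where we use $\kappa\ge L$. This proves the theorem. \qed

\section{Hurwitz spaces with marked fibres}\label{sec:marked}
In this section we prove Theorem \ref{thm:C}. We fix $S$, write $M_n=M_n(S)$, and use rational homology. We replace $\C$ by a large disc $D$ containing $S$ in its interior; the ordering at $\infty$ then trivialises the cover along $\partial D$. A point of $M_n$ gives a covered disc with $n$ active points, whose passive points are those of $S$.

\subsection{Stabilisation}
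For a transposition $t$, let $s_t\colon M_{n-2}\to M_n$ be the map inserting near $*$ a twin with monodromy $t$.

\begin{prop}\label{prop:stab}
The map $s_t\colon H_i(M_{n-2})\to H_i(M_n)$ is an isomorphism for $n\ge L(i+2)$.
\end{prop}
\begin{proof}
For $p\ge0$ let $M_n^{(p)}\to M_n$ be the covering whose fibre is the set of simplices of $\cT$ with $p$ vertices. The components of a space of arc systems in a surface are contractible, so up to homotopy we may use actual arcs instead of isotopy classes.

Deleting the $p$ twins gives a homotopy equivalence $M_n^{(p)}\simeq M_{n-2p}$. Indeed, to undo the deletion one only chooses $p$ disjoint arcs issuing from $*$, each with an interior marked point, and these choices form a contractible space. Under these equivalences $M_n^{(1)}\to M_n$ becomes $s_t$.

The vertices of a simplex are ordered at $*$. Deleting all twins except the $j$-th gives an equivalence $M_n^{(p)}\to M^{(1)}_{n-2p+2}$, and this identifies the $j$-th face map with $s_t$ as well. By Proposition \ref{prop:T} we obtain a spectral sequence
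\[
E^1_{p,j}=H_j(M_{n-2p}),\qquad p\ge0,
\]
converging to zero for $p+j<\fl{n/L}$. The differential $d^1$ is $s_t$ for odd $p$ and zero for even $p$. In particular $E^2_{0,i}$ and $E^2_{1,i}$ are the cokernel and the kernel of the map in the statement.

We argue by induction on $i$. Let $n\ge L(i+2)$. Then $E^\infty_{0,i}=E^\infty_{1,i}=0$. These two positions support no higher differentials, and can only receive them from groups $E^2_{p,j}$ with $j<i$ and $p+j\le i+2$. For such $p$ and $j$ we have $n-2p\ge L(j+2)$, so $E^2_{p,j}=0$ by induction.
\end{proof}

\subsection{The stable homology}
We use two known results. Let $\CHur_{n,\pi}\subset\CHur_n$ be the subspace of covers with total monodromy $\pi\in\fS_d$, where $\pi$ has the parity of $n$.
\begin{itemize}
\item For large $n$ the space $\CHur_{n,\pi}$ is non-empty and connected (Clebsch and Hurwitz; see \cite{Kl}).
\item For $n$ large in terms of $i$ and $d$, each component of $\CHur_n$ maps to $\Conf_n(\C)$ by an isomorphism on $H_i(-;\Q)$ (Landesman and Levy \cite{LL1}).
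\end{itemize}

\begin{defn}
Let $c\subset\fS_d$ be the set of transpositions, on which $\fS_d$ acts by conjugation, and let $\Phi$ be a transitive $\fS_d$-set. We denote by $R(\Phi)$ the chain complex with $R_p(\Phi)=\Q[c^p\times\Phi]$, in which the boundary of $(s_1,\dots,s_p,\varphi)$ is
\[
\sum_{i=1}^p(-1)^i\Big[(s_1,\dots,\widehat{s_i},\dots,s_p,\varphi)-\big(s_1,\dots,s_{i-1},\,s_i\cdot(s_{i+1},\dots,s_p,\varphi)\big)\Big].
\]
\end{defn}

\begin{lem}\label{lem:rack}
The sum of coefficients is an isomorphism $H_p(R(\Phi))\to\Q$ for all $p\ge0$.
\end{lem}
The proof of Lemma \ref{lem:rack} is in Subsection \ref{subsec:rack}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The map $s_t$ covers the map that adds two points to a configuration. The latter is an isomorphism $H_i(\Conf_{n-2}(\C\setminus S))\to H_i(\Conf_n(\C\setminus S))$ for $n-2\ge2i$, see \cite{Se}. By Proposition \ref{prop:stab} it therefore suffices to prove the theorem in the colimit along a sequence of maps $s_t$ in which every $t\in c$ occurs infinitely often.

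Choose disjoint rays from the points $a\in S$ to $\partial D$, ending away from $*$. Filter $M_n$ by the open subspaces in which at most $p$ active points lie on the rays. The stratum with exactly $p$ such points has codimension $p$ and trivial normal bundle. We obtain a spectral sequence converging to $H_*(M_n)$, in which $E^1_{p,j}$ is the $j$-th homology of this stratum. It is compatible with stabilisation and with the analogous spectral sequence for $\Conf_n(\C\setminus S)$.

Transport the labelling of the sheets from $\partial D$ along the left side of the ray of $a$. If this ray carries $p_a$ active points, we read off an element of $c^{p_a}\times\Phi_a$. Here $\Phi_a$ records the ordering of the fibre over $a$: it is the set of sequences of $d$ distinct sheets if $a\in S_u$, and of $d-2$ distinct sheets if $a\in S_r$. In both cases $\Phi_a$ is a transitive $\fS_d$-set.

Once these labels are fixed, what remains of the stratum is, up to a contractible factor, a space of covers of the complement of the rays. This complement is a disc, and the total monodromy around it is determined by the labels. In the colimit all labels occur and the covers of the complement become connected. By the two results recalled above, each choice of labels then contributes one copy of $H_j(\Conf_\infty(\C))$.

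The differential $d^1$ pushes one active point off its ray, to either side, with opposite signs. Pushing it to the right does not change the other labels. Pushing it to the left acts by its monodromy on the labels further along the same ray, including the one in $\Phi_a$. On $H_j(\Conf_\infty(\C))$ both operations are the stabilisation isomorphism. Hence in the colimit
\[
(E^1_{*,j},d^1)\cong\Big(\bigotimes_{a\in S}R(\Phi_a)\Big)\otimes H_j(\Conf_\infty(\C)).
\]
For $\Conf_n(\C\setminus S)$ the same description holds with each $R(\Phi_a)$ replaced by the complex having $\Q$ in every degree and zero differential, and the comparison map is the sum of coefficients. By Lemma \ref{lem:rack} it is an isomorphism on $E^2$.
\end{proof}

\section{Counting covers over finite fields}\label{sec:counting}
In this section we translate Theorems \ref{thm:B} and \ref{thm:C} into estimates for averages over $\cF_g$. We put $n=2g+2d-2$ and $\eta=1/(8L)$, and we assume $n\ge8L$. The letter $C$ denotes a constant depending only on $d$ and $k$, which may change from line to line.

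\subsection{Sums of traces}
There is a finite \'etale cover $\cH_n\to\Conf_n(\mathbb A^1)$ over $\mathbb Z[1/d!]$, carrying a universal curve, such that $\cH_n(\F_q)=\cF_g$ and $\cH_n(\C)=\CHur_{n,1}$; see \cite{RW} and \cite[Section 7]{EVW}. We fix a prime $l\nmid q$, an isomorphism $\overline{\Q}_l\cong\C$, and an embedding into $\C$ of the ring $W$ of Witt vectors of $\overline\F_q$.

\begin{lem}\label{lem:trace}
Let $S\subset\mathbb A^1_{\F_q}$ be a reduced divisor of degree $m$, with a chosen lift to $W$, and let $B=\Conf_r(\mathbb A^1\setminus S)$. Let $\cL$ be a lisse $\overline\Q_l$-sheaf on $B$, pure of weight $0$, whose pullback to $\overline\F_q$ extends to a lisse sheaf on $B_W$. If $H_i(B(\C);\cL)=0$ for $i<i_0$, then
\[
\Big|\sum_{b\in B(\F_q)}\operatorname{tr}(\mathrm{Frob}_b\,|\,\cL)\Big|\le2^{2r+m}\operatorname{rk}(\cL)\,q^{r-i_0/2}.
\]
\end{lem}
The proof of Lemma \ref{lem:trace} is in Subsection \ref{subsec:trace}.

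\subsection{Local statistics}
\begin{defn}
The \emph{type} of $X\in\cF_g$ at a monic irreducible polynomial $P$ is the conjugacy class of the Frobenius of $P$, acting on the unramified points of a geometric fibre over $P$. It is a class in $\fS_d$ if $P$ is unramified, and a class in $\fS_{d-2}$ otherwise.

We define a probability measure $\mu_P$ on types: it is $|P|/(|P|+1)$ times the uniform probability measure on $\fS_d$, plus $1/(|P|+1)$ times the uniform probability measure on $\fS_{d-2}$.
\end{defn}

\begin{prop}\label{prop:equi}
Let $q$ be large in terms of $d$. Then $|\cF_g|\ge q^n/2$. Moreover, let $S$ be a set of monic irreducible polynomials of total degree $m\le n/2$, and let $F$ be a function of the types at $S$ with $|F|\le1$. Then
\[
\Big|\frac1{|\cF_g|}\sum_{X\in\cF_g}F(X)-\int F\prod_{P\in S}d\mu_P\Big|\le C^nq^{-\eta n}.
\]
\end{prop}
\begin{proof}
Fix a decomposition $S=S_u\sqcup S_r$, and put $r=n-\deg S_r\ge n/2$ and $B=\Conf_r(\mathbb A^1\setminus S)$. Let $\cH\to B$ be the pullback of $\cH_n$ along the map adjoining $S_r$ to a configuration. Then $\cH(\F_q)$ consists of the covers that are unramified at $S_u$ and ramified at $S_r$. Let $\Gamma_P$ be $\fS_d$ for $P\in S_u$ and $\fS_{d-2}$ for $P\in S_r$.

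The orderings of the unramified points over a root of $P$ form a $\Gamma_P$-torsor on $\cH\otimes\F_{|P|}$. An irreducible character $\chi_P$ of $\Gamma_P$ thus gives, by tensor induction to $\F_q$, a sheaf on $\cH$ whose trace function is $\chi_P$ of the type at $P$. Let $\cL$ be the direct image on $B$ of the tensor product of these sheaves over $P\in S$. If all $\chi_P$ are trivial, replace $\cL$ by the kernel of its trace map to the constant sheaf.

In either case $\cL$ has finite monodromy and rank at most $C^n$. Over $W$ it is a summand of the direct image of the constant sheaf along $M_r(S)\to B$, contained in the kernel of the trace map. By Theorem \ref{thm:C} its homology vanishes for $i\le r/L-2$. Lemma \ref{lem:trace} gives
\[
\sum_{X\in\cH(\F_q)}\prod_{P\in S}\chi_P(X)=
\begin{cases}
|B(\F_q)|+O(C^nq^{n-\eta n})&\text{if all $\chi_P$ are trivial,}\\
O(C^nq^{n-\eta n})&\text{otherwise.}
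\end{cases}
\]
The number $|B(\F_q)|$ is the coefficient of $u^r$ in
\[
\frac{1-qu^2}{1-qu}\prod_{P\in S}(1+u^{\deg P})^{-1}.
\]
Moving the contour in Cauchy's formula to $|u|=1/2$ gives
\[
|B(\F_q)|=q^n(1-q^{-1})\prod_{P\in S_r}|P|^{-1}\prod_{P\in S}(1+|P|^{-1})^{-1}+O(C^n).
\]
For $S=\emptyset$ we obtain $|\cF_g|=q^n(1-q^{-1})+O(C^nq^{n-\eta n})$, which proves the first statement. For the second, expand $F$ in characters for each of the at most $2^m$ decompositions of $S$. There are at most $C^n$ terms in total, each with coefficient of absolute value at most $1$, and the trivial characters contribute the integral.
\end{proof}

\subsection{Averages of symplectic characters}
\begin{nota}
For $\ell(\lambda)\le g$ we denote by $T_\lambda$ the average over $\cF_g$ of the trace of $\Theta_X$ on $V_\lambda$.
\end{nota}

\begin{prop}\label{prop:Tlambda}
Let $q$ be large in terms of $d$, and suppose $\lambda_1\le k$. Then
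\[
|T_\lambda|\le C^n\,q^{\,\kappa+1-\ell(\lambda)/(2\kappa)}.
\]
\end{prop}
\begin{proof}
The first cohomology of the universal curve, twisted to have weight $0$, gives a lisse sheaf $V_\lambda$ on $\cH_n$, pure of weight $0$. Its rank is at most $2^{2gk}$, because $V_\lambda$ is a summand of the $k$-th tensor power of the exterior algebra on the standard representation. The degree of $\cH_n\to\Conf_n(\mathbb A^1)$ is at most $d^{2n}$. Apply Lemma \ref{lem:trace} with $S=\emptyset$ to the direct image of $V_\lambda$, using Theorem \ref{thm:B}, and divide by $|\cF_g|\ge q^n/2$.
\end{proof}

\section{Moments}\label{sec:moments}
In this section we prove Theorem \ref{thm:A}. We keep the notation of Section \ref{sec:counting}, and we take $g$ large enough that $\eta n\le g$.

\subsection{The Euler product}
The Euler factor of $L_X(z_j)$ at $P$ is $\det(1-y_j\sigma)^{-1}$, where $\sigma$ is the type of $X$ at $P$. It acts on $\C^d/\C$ if $P$ is unramified, and on $\C^{d-2}$ otherwise. The Euler factor at $\infty$ is $(1-q^{-1/2}z_j)^{1-d}$. Thus $E_P$ is the $\mu_P$-average of the Euler factor of $\prod_jL_X(z_j)$ at $P$. We put
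\[
F(z)=\frac1{|\cF_g|}\sum_{X\in\cF_g}\prod_jL_X(z_j),\qquad
F^\infty(z)=\prod_j(1-q^{-1/2}z_j)^{1-d}\prod_PE_P.
\]
Since $\prod_P(1-y_iy_j)=1-z_iz_j$, we have $A=F^\infty\cdot\prod_{i\le j}(1-z_iz_j)$ as power series.

The representation $\C^d/\C$ is irreducible, non-trivial and orthogonal. So the average over $\fS_d$ in the definition of $E_P$ equals $1+\sum_{i\le j}y_iy_j+O(|y|^3)$, and
\[
E_P\prod_{i\le j}(1-y_iy_j)=1+O\big(|P|^{-1}|y|+|y|^3\big).
\]
Hence $A$ converges for $|z_j|<q^{1/6}$, and $|A|\le C$ for $|z_j|\le q^{1/10}$. Every factor is positive at $z=(1,\dots,1)$, so $A(1,\dots,1)>0$.

Let $\nu$ run over partitions with at most $k$ rows, and expand in Schur polynomials:
\[
A(z)=\sum_\nu a_\nu s_\nu(z),\qquad F(z)\prod_{i\le j}(1-z_iz_j)=\sum_\nu b_\nu s_\nu(z).
\]
The coefficient of $s_\nu$ in a symmetric power series is a signed sum of at most $k!$ of its Taylor coefficients of total degree $|\nu|$. Cauchy's estimate therefore gives
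\begin{equation}\label{eq:a}
|a_\nu|\le Cq^{-|\nu|/10}.
\end{equation}

\begin{lem}\label{lem:small}
If $|\nu|\le\eta n$ and $q$ is large in terms of $d$, then $|b_\nu-a_\nu|\le C^nq^{-\eta n/2}$.
\end{lem}
\begin{proof}
It suffices to prove this bound for the coefficients of $F-F^\infty$ of total degree $m\le\eta n$. Expanding the Euler products, a coefficient of $\prod_jL_X(z_j)$ of degree $m$ is $q^{-m/2}$ times a sum over at most $(2q)^m$ tuples of effective divisors on $\mathbb P^1$ of total degree $m$. Each summand is bounded by $d^m$, and depends only on the types of $X$ at the primes in the support of the tuple. The corresponding coefficient of $F^\infty$ is obtained by integrating each summand against $\prod_P\mu_P$. By Proposition \ref{prop:equi}, the difference is at most $(2d)^mq^{m/2}C^nq^{-\eta n}$.
\end{proof}

\subsection{Howe duality}
We define
\[
\chi_\nu(z)=\sum_{\epsilon\in\{\pm1\}^k}\frac{s_\nu(z^\epsilon)\prod_jz_j^{-g\epsilon_j}}{\prod_{i\le j}(1-z_i^{\epsilon_i}z_j^{\epsilon_j})}.
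\]
The Weyl denominator of $\Sp_{2k}$ is, up to sign,
\[
\omega(z)=\prod_jz_j^{-k}\ \prod_{i<j}(z_j-z_i)\ \prod_{i\le j}(1-z_iz_j).
\]
By the Weyl character formula, if $\nu_1\le g$ then $\chi_\nu$ is the character of $\Sp_{2k}$ with highest weight $(g-\nu_k,\dots,g-\nu_1)$. For arbitrary $\nu$ it is zero or, up to sign, an irreducible character. The dimension formula gives, for $|z_j|=1$,
\begin{equation}\label{eq:chi}
|\chi_\nu(z)|\le\big(2(g+k+|\nu|)\big)^{k^2}.
\end{equation}
By \eqref{eq:a} and \eqref{eq:chi}, the main term in Theorem \ref{thm:A} equals $\sum_\nu a_\nu\chi_\nu(z)$. In particular its singularities are removable.

\begin{lem}\label{lem:howe}
We have $F(z)\prod_jz_j^{-g}=\sum_{\nu_1\le g}b_\nu\chi_\nu(z)$. For $\nu_1\le g$ we have $b_\nu=(-1)^{|\nu|}T_{\nu'}$, where $\nu'$ is the conjugate partition.
\end{lem}
\begin{proof}
The dual Cauchy identity for symplectic groups \cite{BG} states that
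\[
\prod_jz_j^{-g}\det(1-z_j\Theta)=\sum_{\nu_1\le g}(-1)^{|\nu|}\operatorname{tr}(\Theta\,|\,V_{\nu'})\,\chi_\nu(z)
\]
for $\Theta\in\Sp_{2g}$. Average it over $\cF_g$, multiply by $\omega(z)\prod_jz_j^{g+k}$, and keep only the monomials in which all exponents are less than $g+k$. On the left we get $\prod_{i<j}(z_j-z_i)\sum_{\nu_1\le g}b_\nu s_\nu$. On the right only the terms with $\epsilon=(1,\dots,1)$ survive, and we get the same expression with $(-1)^{|\nu|}T_{\nu'}$ in place of $b_\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
By Lemma \ref{lem:howe}, the difference to be estimated is
\[
\sum_{|\nu|\le\eta n}(b_\nu-a_\nu)\chi_\nu+\sum_{|\nu|>\eta n,\ \nu_1\le g}(-1)^{|\nu|}T_{\nu'}\chi_\nu-\sum_{|\nu|>\eta n}a_\nu\chi_\nu.
\]
We use \eqref{eq:chi} in all three sums, and note that the first two have at most $(g+1)^k$ terms. The first sum is at most $C^nq^{-\eta n/2}$ by Lemma \ref{lem:small}. In the second we have $\ell(\nu')=\nu_1\ge|\nu|/k>\eta n/k$, so by Proposition \ref{prop:Tlambda} it is at most $C^nq^{\kappa+1-\eta n/(2k\kappa)}$. The third is at most $C^nq^{-\eta n/10}$ by \eqref{eq:a}. Since $C$ does not depend on $q$ or $g$, the total is at most $q^{-\delta g}$ with $\delta=\eta/(4k\kappa)$, once $q$ and $g$ are large in terms of $d$ and $k$.

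Finally, put $l_j=g-\nu_j+j$. The dimension formula reads
\[
\chi_\nu(1,\dots,1)=s_\nu(1,\dots,1)\prod_{i\le j}\frac{l_i+l_j}{i+j}.
\]
This is a polynomial in $g$ of degree $k(k+1)/2$, whose coefficients grow polynomially with $|\nu|$. By \eqref{eq:a}, $\sum_\nu a_\nu\chi_\nu(1,\dots,1)$ is therefore a polynomial in $g$, with leading term $A(1,\dots,1)(2g)^{k(k+1)/2}/\prod_{i\le j}(i+j)$. Since $\prod_{i\le j}(i+j)=\prod_j(2j)!/j!$, the proof is complete. \qed

\appendix
\section{Deferred proofs}\label{sec:deferred}
\subsection{Proof of Lemma \ref{lem:flow}}\label{subsec:flow}
We treat both cases at once. In case (b) we put $r=1$ and regard the site as the final segment of its tether. Thus every vertex is an arc using $r$ sites. Let $K$ be the complex and put $h=\fl{s/2r}$. We use induction on $s$, and we may assume $h\ge1$.

Cutting $\Sigma$ along a tree that meets $\partial\Sigma$ in one base point, and contains every site it meets, gives a surface of the same kind with more base points. In case (b) the covering stays connected, because the sites are not punctures of $\Sigma$. In case (a) we are also free to regard some sites as punctures.

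\emph{There is a vertex $v$.} This is clear in case (a). In case (b), connectedness of $\hat\Sigma$ gives a generic path from $\Delta$ to a site that has the required lift. Take the self-crossing nearest to the end of the path, and push the transverse strand along the final segment and across the site. This preserves the homotopy class in $\Sigma$ and removes one crossing. Iterating gives a tether.

\emph{Reduction to a subcomplex.} Let $K'\subset K$ be spanned by the vertices that use no site of $v$. Filter $\Ch(K)/\Ch(K')$ by the number of vertices not in $K'$. The graded pieces are indexed by simplices $\beta$ with $b\ge1$ vertices, none of them in $K'$. The piece of $\beta$ is the chain complex, shifted by $b$, for the surface cut along $\beta$, with the remaining sites of $v$ regarded as punctures. At least $s-2rb$ sites are left, so by induction the piece has height at least $h$. It remains to show that every cycle $z\in\Ch(K')$ of degree $j<h$ bounds in $\Ch(K)$.

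\emph{Surgery.} Represent the vertices of $z$ by arcs, so that vertices of a common simplex of $z$ are disjoint, and so that the arcs cross $v$ transversally at distinct points. We use induction on the number of these crossings. If there are none, then $z$ lies in the link of $v$ and bounds.

Otherwise let $w$ be the arc whose crossing is nearest to the free end of $v$, and call the part of $v$ beyond this crossing the \emph{tail}. Let $w'$ be obtained from $w$ by pushing it along the tail and across the end of $v$. Then $w'$ is again a vertex of $K'$: in case (b), it is homotopic to $w$ in $\Sigma$, and so has the required lift.

Write $z=w*\alpha+\gamma$, where $\alpha$ and $\gamma$ do not involve $w$. Then $\alpha$ is a cycle of degree $j-1$, whose arcs miss both $w$ and the tail. It therefore defines a cycle in the complex $K''$ of the surface cut along $w$ and the tail, with the remaining sites of $v$ regarded as punctures. This surface has at least $s-2r$ sites, so $\hgt(K'')\ge h-1$ and $\alpha$ bounds in $K''$. Since $K''$ maps to the links of both $w$ and $w'$, the cycle $w*\alpha-w'*\alpha$ bounds in $K$. Thus $z$ is homologous to $w'*\alpha+\gamma$, which has one crossing fewer. \qed

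\subsection{Proof of Lemma \ref{lem:rack}}\label{subsec:rack}
Write $R=R(\Phi)$ and $G=\fS_d$. The diagonal action of $G$ on $R$ commutes with the differential. For $s\in c$, the map $x\mapsto(s,x)$ is a chain homotopy between the action of $s$ and the identity. So $G$ acts trivially on $H_*(R)$, and the projection of $R$ to the coinvariants $R_G$ is a quasi-isomorphism.

In $R_G$ the term $i=1$ of the differential vanishes. Hence $R_G$ is the direct sum of $\Q[\Phi]_G=\Q$ in degree $0$ and of the complex $(\Q[c]\otimes R)_G$ shifted by $1$. It follows that $H_0(R)=\Q$, and that for $p\ge1$
\[
H_p(R)\cong\big(\Q[c]\otimes H_{p-1}(R)\big)_G\cong H_{p-1}(R),
\]
because $c$ is a single orbit. These isomorphisms preserve the sum of coefficients. \qed

\subsection{Proof of Lemma \ref{lem:trace}}\label{subsec:trace}
Over $W$, the ordered configuration space of $\mathbb A^1\setminus S$ has a smooth projective compactification whose boundary is a relative normal crossings divisor; it is an iterated blow-up of $(\mathbb P^1)^r$. The fraction field of $W$ has characteristic $0$, so every lisse sheaf is tamely ramified along this boundary. Its compactly supported cohomology is therefore the same on the special and on the geometric generic fibre \cite[Section 4.7]{Ka}; compare \cite[Section 7]{EVW}. Taking $\fS_r$-invariants and using Poincar\'e duality, we get
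\[
H^{2r-i}_c(B_{\overline\F_q};\cL)\cong H_i(B(\C);\cL).
\]
By Deligne's theorem \cite{De}, the eigenvalues of Frobenius on this group have absolute value at most $q^{r-i/2}$.

Stratify $B(\C)$ by the numbers of points on $m$ disjoint rays issuing from $S$, and by the Fox--Neuwirth cell of the remaining points. This decomposes $B(\C)$ into at most $\binom{r+m}{m}2^r\le2^{2r+m}$ open cells. So the total dimension of the cohomology is at most $2^{2r+m}\operatorname{rk}(\cL)$, and the Grothendieck--Lefschetz trace formula gives the bound. \qed

\begin{thebibliography}{MPPRW}
\bibitem[AK]{AK} J.~C. Andrade and J.~P. Keating, \emph{Conjectures for the integral moments and ratios of $L$-functions over function fields}, J. Number Theory 142 (2014).
\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
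\bibitem[Bi1]{Hur2} A. Bianchi, \emph{Hurwitz-Ran spaces}, arXiv preprint (2021).
\bibitem[Bi2]{Hur4} A. Bianchi, \emph{Moduli spaces of Riemann surfaces as Hurwitz spaces}, arXiv:2112.10864.
\bibitem[Bi3]{Bi26} A. Bianchi, \emph{Stable rational cohomology splitting of moduli of branched covers of curves}, arXiv:2609.36884.
\bibitem[BG]{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).
\bibitem[BFMWZ]{BFMWZ} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel and M. Zaremsky, \emph{The braided Thompson's groups are of type $F_\infty$}, J. Reine Angew. Math. 718 (2016).
\bibitem[CFKRS]{CFKRS} J.~B. Conrey, D.~W. Farmer, J.~P. Keating, M.~O. Rubinstein and N.~C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
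\bibitem[EVW]{EVW} J.~S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[EG]{EG} P. Etingof and M. Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra 177 (2003).
\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).
\bibitem[HW]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010).
\bibitem[Ka]{Ka} N.~M. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem[Kl]{Kl} P. Kluitmann, \emph{Hurwitz action and finite quotients of braid groups}, Contemp. Math. 78 (1988).
\bibitem[LL1]{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[LL2]{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and asymptotic BKLPR moments}, arXiv preprint (2025).
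\bibitem[Ma]{Ma} Z.~Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen-Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.
\bibitem[MPPRW]{MPPRW} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[Pu]{Pu} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).
\bibitem[RW]{RW} M. Romagny and S. Wewers, \emph{Hurwitz spaces}, S\'emin. Congr. 13, Soc. Math. France (2006).
\bibitem[Se]{Se} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).
\bibitem[SST]{SST} A. Shankar, A. S\"odergren and N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv preprint (2021).
\bibitem[SW]{SW} R. Skipper and X. Wu, \emph{Finiteness properties for relatives of braided Higman--Thompson groups}, Groups Geom. Dyn. 17 (2023).
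\end{thebibliography}
\end{document}
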